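\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\BB}{\mathbb B}
\newcommand{\Sph}{\mathbb S^{d-1}}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\Pt}{\mathcal P_\tau}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\fil}{\operatorname{fill}}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\vp}{\varphi}

\title[The Wulff construction for the random field Ising model]{Stochastic Homogenisation and the Wulff Construction for the Random Field Ising Model}
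\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Wulff construction for the random field Ising model on $\Z^d$, $d\ge3$, at every temperature below the critical temperature of the pure model, provided the Gaussian field is weak. For almost every field the magnetisation profile satisfies a large deviation principle of surface order, whose rate function is a deterministic anisotropic perimeter. The surface tension is given by an asymptotic cell formula, as in the stochastic homogenisation of free-discontinuity problems. This formula, and its identification with the cost of an interface between the extremal phases, hold at every temperature and for every strength of the disorder.
\end{abstract}

\maketitle

{\small\noindent\textbf{Keywords:} Random field Ising model, Wulff construction, surface tension, stochastic homogenisation, large deviations.}

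\section{Introduction}

This paper concerns the shape of droplets in the \emph{random field Ising model} (RFIM), the spin system on $\Z^d$ with Gibbs weight
\begin{equation}\label{intro:weight}
\exp\Big(\beta\sum_{xy}\sigma_x\sigma_y+\theta\sum_x h_x\sigma_x\Big),\qquad \sigma_x\in\{-1,1\}.
\end{equation}
Here the first sum is over nearest neighbours, the $h_x$ are independent standard Gaussian variables, and $\theta>0$ is the strength of the disorder. For $d\ge3$, at low temperature and weak disorder, the model has two ordered phases with magnetisations $\pm m^*$. We ask how unlikely it is to see a macroscopic amount of one phase inside the other, and what shape it takes.

Our main result answers both questions when $\beta$ exceeds the critical value $\beta_c$ of the pure model and $\theta\le\theta_0(d,\beta)$. For almost every $h$, in a box of side $N$ with plus boundary condition, the minus phase occupies approximately the region $NE$ with probability
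$$
\exp\Big(-N^{d-1}\int_{\partial^*E}\tau(\nu_E)\,d\mathcal H^{d-1}+o(N^{d-1})\Big),
$$
where $\tau$ is a deterministic norm. All other magnetisation profiles have infinite cost at this scale. Consequently, a magnetisation deficit is realised by a single droplet with the Wulff shape of $\tau$.

\subsection{A brief review of earlier work.}
For the pure Ising model the Wulff construction is due to Dobrushin, Koteck\'y, and Shlosman \cite{DKS} in the plane (see \cite{IS} for all $\beta>\beta_c$). For $d\ge3$ it is due to Bodineau \cite{Bo99} and to Cerf and Pisztora \cite{CP}, and it holds for all $\beta>\beta_c$ by \cite{Bo05,Bo06}. The closest result with disorder is that of Wouts \cite{Wo}, who treats random ferromagnetic \emph{couplings}.

The RFIM has no long range order in the plane \cite{AW}. For $d\ge3$ long range order was proved by Imbrie \cite{Im} at zero temperature and by Bricmont and Kupiainen \cite{BK} at low temperature. Ding and Zhuang \cite{DZ} gave a short proof, and Ding, Liu, and Xia \cite{DLX} reached all $\beta>\beta_c$ for small $\theta$. On interfaces we mention the work of Bovier and K\"ulske \cite{BoK} on a solid-on-solid approximation, and the $\Gamma$-limit found by Dirr and Orlandi \cite{DO} for a Ginzburg--Landau energy with a random field whose strength vanishes in the limit. To our knowledge, neither a surface order large deviation principle nor a Wulff theorem was available for \eqref{intro:weight} with fixed $\theta>0$, even at very low temperature. We obtain both for all $\beta>\beta_c$, as in \cite{DLX}.

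On the variational side, Cagnetti, Dal Maso, Scardia, and Zeppieri \cite{CDMSZ} proved that stationary random free-discontinuity functionals homogenise, and that the limit surface density is given by a cell formula. Their work builds on results for ferromagnetic energies at zero temperature \cite{ACR,BP}.

\subsection{The random field as a volume term.}
Neither theory applies directly to \eqref{intro:weight}. The field destroys the spin-flip symmetry, the Griffiths inequalities, and the monotonicity of the random-cluster representation, on which \cite{CP,Wo} rely. It also violates the coercivity assumed in \cite{CDMSZ}: it is a volume term without a sign, of total mass $N^d$, which competes with a surface term of order $N^{d-1}$. The two terms decouple only through cancellations, and this requires $d\ge3$.

\subsection{The main result: Strategy and sources of the proof.}
We carry over to free energies the central idea of \cite{CDMSZ}. The energy of an interface is regarded as a subadditive function of $(d-1)$-dimensional tiles, each completed to a $d$-dimensional rotated cube. One shows that its normalised limit does not depend on the centre of the cube, and then identifies this limit with the macroscopic surface density by blow-up.

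In the \emph{first step} the minimum problem of \cite{CDMSZ} is replaced by the set function
$$
T(\eta,\vp,\La)=\E\log Z^{+,|\vp|}_\La-\E\log Z^{\eta,\vp}_\La ,
$$
where $\eta$ is a boundary condition and $\vp$ an auxiliary deterministic field. For $\vp=0$ this is the mean of the two-replica tension used in the planar RFIM by Aizenman, Harel, and Peled \cite{AP,AHP}. It is subadditive by the FKG inequality (compare \cite{MMR} for the pure model). Gaussian concentration takes the place of the ergodic theorems of \cite{CDMSZ}.

In the \emph{second step} we compute the cost of the profiles with values $\pm m^*$. We force such a profile by a field $\vp$ of order $1/N$, a scaling used in \cite{SS}. The main point is Lemma~\ref{l:cube}: in such a field, convexity of the free energy allows us to impose boundary conditions around a flat piece of interface at negligible cost. Its proof combines this observation with a bound on the tension by the number of disagreements, in the spirit of \cite{AP}. This step needs no coarse graining and holds for all $\beta$ and $\theta$.

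In the \emph{third step} we exclude all other profiles, in particular any third phase. We run a Peierls argument on three independent replicas, two of which serve as samples of the plus and minus phases. Flipping the field together with the spins is the idea of \cite{DZ}, its use with Pisztora's blocks is that of \cite{DLX}, and the multiscale bound on the disorder goes back to \cite{Ch,FFS}. Here these tools are applied to all large contours at once. Replicas in the same phase are compared by the cluster swap of \cite{vdB,Sh,AHP}.

\subsection{Plan of the paper.}
Section~\ref{S:not} fixes the notation. Section~\ref{S:set} describes the model and states the results. The three steps are carried out in Sections \ref{S:cell}, \ref{S:pure}, and \ref{S:tight}. The estimate on the disorder used in the last step is proved in the Appendix.

\section{Notation}\label{S:not}

\begin{itemize}
\item[(a)] The dimension $d\ge3$ is fixed. The letters $C,c$ denote positive constants depending only on $d$ and $\beta$. Any further dependence is shown by a subscript.
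\item[(b)] Edges join nearest neighbours of $\Z^d$. For $\La\subset\Z^d$, $\#\La$ is its cardinality and $\partial\La$ is the set of sites outside $\La$ with a neighbour in $\La$. An edge \emph{touches} $\La$ if it has an endpoint in $\La$. A subset of $\R^d$ used as a set of sites stands for its intersection with $\Z^d$.
\item[(c)] For $\nu\in\Sph$ we fix an orthogonal matrix $R_\nu$ with $R_\nu e_d=\nu$, and set $Q^\nu_t(y):=y+R_\nu(-\frac t2,\frac t2)^d$. The function $u_{y,\nu}$ equals $1$ where $(x-y)\cdot\nu\ge0$ and $-1$ elsewhere.
\item[(d)] For $E\subset\R^d$ we set $u_E:=1-2\chi_E$. If $E$ has finite perimeter $\Per(E)$ in $\R^d$, then $\partial^*E$ is its reduced boundary and $\nu_E$ its outer normal.
\item[(e)] $D:=(0,1)^d$ and $\La_N:=\{0,\dots,N-1\}^d$. The space $\X:=\{v\in L^\infty(D):|v|\le1\}$ carries the weak$^*$ topology, which is compact and metrisable.
\item[(f)] The \emph{profile} of $\sigma\in\{\pm1\}^{\La_N}$ is the function $\sigma^N\in\X$ equal to $\sigma_x$ on $N^{-1}(x+[0,1)^d)$.
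\item[(g)] Two points of $\Z^d$ are $*$-adjacent if their distance in the maximum norm is $1$. In Section~\ref{S:tight} and in the Appendix, distances and diameters refer to the maximum norm.
\end{itemize}

\section{The model and the statements of the main results}\label{S:set}

\subsection{The model}
Fix $\beta,\theta>0$. We write $\PP$ and $\E$ for the law of, and the expectation over, the independent standard Gaussian variables $(h_x)_{x\in\Z^d}$.

\begin{defn}[Gibbs measures]
For a finite set $\La\subset\Z^d$, $\eta\in\{\pm1\}^{\Z^d}$, and a deterministic field $\vp\colon\Z^d\to\R$, let
$$
Z^{\eta,\vp}_\La:=\sum_{\sigma=\eta\text{ off }\La}\exp\Big(\beta\sum_{xy\text{ touches }\La}\sigma_x\sigma_y+\sum_{x\in\La}(\theta h_x+\vp_x)\sigma_x\Big),
$$
and let $\mu^{\eta,\vp}_\La$ be the corresponding probability measure. We omit $\vp$ when $\vp=0$, and we set $\mu_N:=\mu^+_{\La_N}$. The \emph{spontaneous magnetisation} is
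$$
m^*:=\inf_{\La\ni0}\E\mu^+_\La(\sigma_0)=\lim_{\La\uparrow\Z^d}\E\mu^+_\La(\sigma_0)\ge0 .
$$
\end{defn}

We write $\mu(f)$ for the expectation of $f$, and $\mu_N(U)$ for $\mu_N(\sigma^N\in U)$ when $U\subset\X$. The following facts are standard (see \cite[Chapter 3]{FV} for the first three).
\begin{itemize}
\item[(I1)] (monotonicity) The measures $\mu^{\eta,\vp}_\La$ have the Markov property and are stochastically increasing in $\eta$ and $\vp$. By the FKG inequality $\log Z$ is supermodular in the fields, so that $Z^{\eta,\vp}_\La Z^{-\eta,-\vp}_\La\le Z^{+,|\vp|}_\La Z^{-,-|\vp|}_\La$.
\item[(I2)] (finite energy) Flipping $\eta$ at one site of $\partial\La$ changes each exponent by at most $4d\beta$.
\item[(I3)] (symmetry) Changing the signs of $\sigma,\eta,\vp$, and $h$ preserves the weights and the law of $h$.
\item[(I4)] (concentration) A centred $a$-Lipschitz function of a standard Gaussian vector exceeds $s>0$ with probability at most $e^{-s^2/(2a^2)}$. The function $h\mapsto\log Z^{\eta,\vp}_\La$ is $\theta\sqrt{\#\La}$-Lipschitz.
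\end{itemize}

We now recall the deeper results needed in Section~\ref{S:tight}. Let $\Phi$ be the infinite volume random-cluster measure with $q=2$ and $p=1-e^{-2\beta}$, which is unique by \cite{Bo06}. Let $\langle\cdot\rangle^+$ be the plus state of the pure Ising model.

\begin{thm}[Known results]\label{t:known}
Let $\beta>\beta_c$.
\begin{itemize}
\item[(a)] {\rm\cite[Theorem 1.1]{DLX}} If $\theta$ is small enough, depending on $d$ and $\beta$, then $m^*>0$.
\item[(b)] {\rm\cite[Theorem 3.1]{Pi}, \cite{Bo05}} With $\Phi$-probability tending to $1$ as $K\to\infty$, the restriction of the configuration to $[-2K,3K)^d$ has exactly one cluster of diameter at least $K$, and $[0,K)^d$ meets an infinite cluster.
\item[(c)] {\rm\cite[Theorem 1.1]{DGR}} $\langle\sigma_x\sigma_y\rangle^+-\langle\sigma_x\rangle^+\langle\sigma_y\rangle^+\le e^{-c|x-y|}$.
\item[(d)] {\rm\cite[Corollary 1.4]{DGR}} If the event $A$ depends on the edges in $[-r,r]^d$, and $B$ on the edges not in $[-2r,2r]^d$, then $\Phi(A\cap B)\le(1+e^{-cr})\Phi(A)\Phi(B)$.
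\end{itemize}
\end{thm}

\subsection{The main results}
The first theorem defines the surface tension. It is proved in Section~\ref{S:cell}, except for convexity, which is proved at the end of Section~\ref{S:pure}.

\begin{thm}[Cell formula]\label{t:cell}
For all $\beta,\theta>0$ there is a deterministic even Lipschitz function $\tau\colon\Sph\to[0,+\infty)$ such that, almost surely, for every $y\in\R^d$ and $\nu\in\Sph$,
\begin{equation}\label{cell}
\tau(\nu)=\lim_{t\to+\infty}\frac1{t^{d-1}}\log\frac{Z^+_{Q^\nu_t(ty)}}{Z^{u_{ty,\nu}}_{Q^\nu_t(ty)}} .
\end{equation}
The positively one-homogeneous extension of $\tau$ is convex.
\end{thm}

For a set $E\subset D$ of finite perimeter we define
$$
\Pt(E):=\int_{\partial^*E}\tau(\nu_E)\,d\mathcal H^{d-1},
$$
where the integral includes $\partial^*E\cap\partial D$. The next two theorems are proved in Sections \ref{S:pure} and \ref{S:tight}.

\begin{thm}[Cost of pure profiles]\label{t:pure}
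Let $\beta,\theta>0$. Almost surely, for every $E\subset D$ of finite perimeter,
$$
\inf_U\liminf_{N\to\infty}\frac{\log\mu_N(U)}{N^{d-1}}=\inf_U\limsup_{N\to\infty}\frac{\log\mu_N(U)}{N^{d-1}}=-\Pt(E),
$$
where $U$ ranges over the open neighbourhoods of $m^*u_E$ in $\X$.
\end{thm}

Let $\X_a:=\{m^*u_E:E\subset D,\ \Per(E)\le a\}$. This is a compact subset of $\X$.

\begin{thm}[Exponential tightness]\label{t:tight}
Let $\beta>\beta_c$. There is $\theta_0=\theta_0(d,\beta)>0$ such that for $\theta\le\theta_0$ we have $m^*>0$ and the following holds almost surely. For every $M>0$ there is $a<+\infty$ such that
$$
\limsup_{N\to\infty}N^{1-d}\log\mu_N(F)\le-M\quad\text{for every closed set }F\subset\X\setminus\X_a .
$$
\end{thm}

Together they give our main result.

\begin{thm}[Quenched large deviation principle]\label{t:ldp}
Let $\beta>\beta_c$ and $\theta\le\theta_0$. Then $\tau>0$ on $\Sph$. Define $I\colon\X\to[0,+\infty]$ by
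$$
I(v):=\begin{cases}\Pt(E)&\text{if }v=m^*u_E\text{ with }E\subset D\text{ of finite perimeter},\\+\infty&\text{otherwise.}\end{cases}
$$
Then $I$ is lower semicontinuous and, almost surely, for every open $U\subset\X$ and every closed $F\subset\X$,
$$
\liminf_{N\to\infty}\frac{\log\mu_N(U)}{N^{d-1}}\ge-\inf_UI,\qquad\limsup_{N\to\infty}\frac{\log\mu_N(F)}{N^{d-1}}\le-\inf_FI .
$$
\end{thm}

\begin{proof}
If $v\notin\bigcup_a\X_a$, then for every $a$ some closed neighbourhood of $v$ misses $\X_a$. By Theorems \ref{t:pure} and \ref{t:tight}, for every $v\in\X$ both infima in Theorem~\ref{t:pure}, taken over the neighbourhoods of $v$, equal $-I(v)$. This gives the lower semicontinuity and the lower bound. The upper bound follows by covering the compact set $F$ with finitely many neighbourhoods.

The same two theorems show that $\Pt(E)<M$ implies $\Per(E)\le a$. Suppose that $\tau(\nu)=0$, and fix a cube $Q=Q^\nu_r(y)\subset D$. The laminates $E_j:=\{x\in Q:\sin(jx\cdot\nu)>0\}$ have bounded energy $\Pt(E_j)$ and unbounded perimeter, a contradiction.
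\end{proof}

Let $W:=\{x\in\R^d:x\cdot\nu\le\tau(\nu)\text{ for all }\nu\in\Sph\}$ be the Wulff shape. For $|m|<m^*$ let $W_m$ be the dilate of $W$ with volume $\alpha:=(m^*-m)/(2m^*)$. If $m$ is close to $m^*$, a translate of $W_m$ is contained in $D$.

\begin{cor}[Wulff construction]\label{c:wulff}
Let $\beta>\beta_c$ and $\theta\le\theta_0$, and assume that a translate of $W_m$ is contained in $D$. Let $F_m:=\{v\in\X:\int_Dv\le m\}$. Almost surely,
$$
\lim_{N\to\infty}N^{1-d}\log\mu_N(F_m)=-d\,|W|^{1/d}\alpha^{(d-1)/d},
$$
and for every open set $U\supset\{m^*u_{y+W_m}:y+W_m\subset\overline D\}$,
$$
\limsup_{N\to\infty}N^{1-d}\log\mu_N\big(\sigma^N\notin U\,\big|\,\sigma^N\in F_m\big)<0 .
$$
\end{cor}

\begin{proof}
We have $m^*u_E\in F_m$ if and only if $|E|\ge\alpha$. By Wulff's theorem \cite{FM}, $\Pt(E)\ge d|W|^{1/d}|E|^{(d-1)/d}$, and for $|E|>0$ equality holds exactly for the translates of dilates of $W$. Slightly larger dilates than $W_m$ still fit in $D$ and give interior points of $F_m$. Hence $I$ has the same infimum on $F_m$ and on its interior. On the compact set $F_m\setminus U$ the infimum is strictly larger, by lower semicontinuity and the equality case. Both claims now follow from Theorem~\ref{t:ldp}.
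\end{proof}

\begin{rem}
The smallness of $\theta$ is used only in Theorem~\ref{t:tight}. Some restriction is necessary, because $m^*=0$ for large $\theta$ (see \cite[Appendix A]{AP}). We do not prove that Theorem~\ref{t:ldp} extends to all pairs $(\beta,\theta)$ with $m^*>0$.
\end{rem}

\section{Proof of the cell formula for the surface tension}\label{S:cell}

We start from the properties of the set function
$$
T(\eta,\vp,\La):=\E\log Z^{+,|\vp|}_\La-\E\log Z^{\eta,\vp}_\La .
$$
Passing from $\La$ to $\La\setminus S$ will be called \emph{freezing} $S$.

\begin{lem}\label{l:T}
The function $T$ has the following properties.
\begin{itemize}
\item[(a)] $T(\eta,\vp,\La)=T(-\eta,-\vp,\La)\ge0$. Moreover, $T$ is invariant under integer translations, and additive over disjoint sets not joined by an edge.
\item[(b)] $T$ depends on $\eta$ only through its values on $\partial\La$, and changes by at most $4d\beta$ when one of them is flipped. It changes by at most $2\sum_{\La}|\vp_x-\vp'_x|$ when $\vp$ is replaced by $\vp'$.
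\item[(c)] $T(\eta,\vp,\La)\ge T(\eta,0,\La)$.
\item[(d)] For $S\subset\La$, let $J$ be the number of edges $xy$ with $\eta_x\ne\eta_y$ that touch $\La$ but not $\La\setminus S$. Then
\begin{equation}\label{freeze}
T(\eta,\vp,\La)=T(\eta,\vp,\La\setminus S)+\sum_{x\in S}(|\vp_x|-\eta_x\vp_x)+2\beta J-\rho(S),
\end{equation}
where
$$
\rho(S):=\E\log\frac{\mu^{+,|\vp|}_\La(\sigma=+1\text{ on }S)}{\mu^{\eta,\vp}_\La(\sigma=\eta\text{ on }S)}\ge0 .
$$
If $\eta\vp\ge0$ on $S$, then $\rho(S)\le8d\beta\,\#S$.
\end{itemize}
\end{lem}

\begin{proof}
Properties (a) and (b) follow from (I1)--(I3). By (I1) and (I3) we have $|\E\mu^{\eta,s\vp}_\La(\sigma_x)|\le\E\mu^{+,s|\vp|}_\La(\sigma_x)$ for $s\ge0$. Hence $s\mapsto T(\eta,s\vp,\La)$ has nonnegative derivative, which gives (c).

The product $Z^{\eta,\vp}_\La\,\mu^{\eta,\vp}_\La(\sigma=\eta\text{ on }S)$ equals $Z^{\eta,\vp}_{\La\setminus S}$ times the weight of the frozen sites and edges. We take logarithms and expectations, and subtract the result from the same identity for $(+,|\vp|)$. This gives \eqref{freeze}.

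The quantity $\rho$ is additive when sites are frozen one after another, so it is enough to prove the bounds for $S=\{x\}$. By (I3) we may assume $\eta_x=1$. Then $\rho\ge0$ by (I1). If $\vp_x\ge0$, the two measures have the same field at $x$. The conditional probability that $\sigma_x=1$, given the neighbours, then varies by a factor of at most $e^{8d\beta}$, so $\rho\le8d\beta$.
\end{proof}

Let $Q_i\subset\La$ be disjoint sets, no two of which are joined by an edge. Freezing the rest of $\La$ we get the subadditivity inequality
\begin{equation}\label{subadd}
T(\eta,\vp,\La)\le\sum_i\Big(T(\eta,0,Q_i)+2\sum_{x\in Q_i}|\vp_x|\Big)+\sum_{x\in\La}(|\vp_x|-\eta_x\vp_x)+2\beta J,
\end{equation}
where $J$ counts the edges with $\eta_x\neq\eta_y$ that touch $\La$ but none of the $Q_i$. In particular,
$$
a_t(y,\nu):=t^{1-d}\,T(u_{y,\nu},0,Q^\nu_t(y))
$$
satisfies $0\le a_t\le C$ for $t\ge1$.

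\begin{prop}\label{p:mean}
There is an even Lipschitz function $\tau$ on $\Sph$ such that, for every $\nu$,
$$
\lim_{t\to+\infty}\sup_{y\in\R^d}|a_t(y,\nu)-\tau(\nu)|=0 .
$$
\end{prop}

\begin{proof}
We claim that for all $y,y',\nu,\nu'$ and $t\ge s\ge1$, with $\e:=|\nu-\nu'|$,
\begin{equation}\label{tiling}
a_t(y,\nu)\le a_s(y',\nu')+C(\e+1/s+s/t).
\end{equation}
We may assume that $\e+1/s+s/t$ is small. Choose an orthogonal matrix $R$ with $Re_d=\nu$ and $|R-R_{\nu'}|\le C\e$, and let $s':=(1+C\e)s+C$. Tile the hyperplane $y+\nu^\perp$ by $(d-1)$-dimensional cubes of side $s'$, with edges parallel to $Re_1,\dots,Re_{d-1}$. Complete the tile with centre $p_i$ to the cube $p_i+R(-\frac{s'}2,\frac{s'}2)^d$, and keep only the cubes contained in $Q^\nu_t(y)$. There are at most $(t/s)^{d-1}$ of them.

Pick $y_i\in y'+\Z^d$ with $|y_i-p_i|\le\sqrt d$, and set $Q_i:=Q^{\nu'}_s(y_i)$. For a suitable $C$, the cube $Q_i$ lies in the $i$-th completed cube, at distance at least $1$ from its boundary. It also contains the cube $p_i+R(-\frac{s''}2,\frac{s''}2)^d$, with $s'':=(1-C\e)s-C$. Hence \eqref{subadd} applies with $\eta=u_{y,\nu}$, $\vp=0$, and
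$$
J\le C(\e+1/s+s/t)\,t^{d-1}.
$$
The functions $u_{y,\nu}$ and $u_{y_i,\nu'}$ differ at no more than $C(\e s+1)s^{d-2}$ sites of the lattice boundary of $Q_i$. By Lemma~\ref{l:T}(a),(b),
$$
T(u_{y,\nu},0,Q_i)\le s^{d-1}\big(a_s(y',\nu')+C(\e+1/s)\big),
$$
and \eqref{tiling} follows. Letting first $t\to+\infty$ and then $s\to+\infty$ we obtain
$$
\limsup_{t\to+\infty}\sup_ya_t(y,\nu)\le\liminf_{s\to+\infty}\inf_{y'}a_s(y',\nu')+C|\nu-\nu'| .
$$
For $\nu'=\nu$ this gives the uniform convergence, and then for general $\nu'$ the Lipschitz bound. The argument allows different choices of the matrices $R_\nu$ for the large and the small cubes, so $\tau$ does not depend on this choice. Since $u_{y,-\nu}=-u_{y,\nu}$ off the hyperplane, Lemma~\ref{l:T}(a),(b) shows that $\tau$ is even.
\end{proof}

\begin{proof}[Proof of \eqref{cell}]
For $k\in\mathbb N$ consider all $t\in[k,k+1]$, $|y|\le k$, and $\nu\in\Sph$. The partition functions in \eqref{cell} are determined by the traces of $2d+1$ half-spaces on a fixed set of at most $Ck^{2d}$ sites. Half-spaces have polynomially many traces on a finite set, so there are at most $Ck^C$ distinct partition functions. By (I4), the logarithm of each deviates from its mean by more than $k^{d-5/4}$ with probability at most $2\exp(-ck^{d-5/2}/\theta^2)$. Since $d\ge3$, the Borel--Cantelli Lemma and Proposition~\ref{p:mean} give \eqref{cell}.
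\end{proof}

\section{Proof of the large deviation estimates: pure profiles}\label{S:pure}

In this section we prove Theorem~\ref{t:pure}. We first relate weak fields to $m^*$.

\begin{lem}\label{l:mag}
The following hold.
\begin{itemize}
\item[(a)] For every $\delta>0$ there are $r,\gamma>0$ such that $\E\mu^{\eta,\vp}_\La(\sigma_x)\le m^*+\delta$ whenever $\La$ contains $x+[-r,r]^d$ and $\vp\le\gamma$ on this cube.
\item[(b)] If $\vp\ge0$ and $x\in\La$, then $\E\mu^{+,\vp}_\La(\sigma_x)\ge m^*$.
\item[(c)] For every finite set $U$ and every constant field $\gamma>0$,
$$
\sum_{x\in U}\E\mu^{-,\gamma}_U(\sigma_x)\ge m^*\#U-\frac{8d\beta}\gamma\,\#\partial U .
$$
\end{itemize}
\end{lem}

\begin{proof}
By (I1) the quantity in (a) is at most $\E\mu^{+,\gamma}_{[-r,r]^d}(\sigma_0)$, which tends to $m^*$ as $\gamma\to0$ and then $r\to\infty$. Part (b) follows from (I1) and the definition of $m^*$.

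For (c), the functions $f^\pm(s):=\E\log Z^{\pm,s}_U$ are convex, and $|f^+-f^-|\le4d\beta\,\#\partial U$. Using (b) in the last step, we get
$$
\gamma(f^-)'(\gamma)\ge f^-(\gamma)-f^-(0)\ge f^+(\gamma)-f^+(0)-8d\beta\,\#\partial U\ge\gamma m^*\#U-8d\beta\,\#\partial U .\qedhere
$$
\end{proof}

For $\vp\in L^1(D)$ and $x\in\La_N$ we set
$$
\vp^N_x:=N^{d-1}\int_{N^{-1}(x+[0,1)^d)}\vp,\qquad T_N(\vp):=N^{1-d}\,T(+,\vp^N,\La_N).
$$
The functional $T_N$ is nonnegative and $2$-Lipschitz on $L^1(D)$. If $\vp$ is Riemann integrable, replacing $\vp^N_x$ by $N^{-1}\vp(x/N)$ changes $T_N(\vp)$ by $o(1)$, by Lemma~\ref{l:T}(b).

\begin{prop}\label{p:laplace}
Almost surely, for every $\vp\in L^1(D)$,
$$
N^{1-d}\log\mu_N\Big(e^{N^{d-1}\int_D\vp\,\sigma^N}\Big)=m^*\|\vp\|_{1}-T_N(\vp)+o(1)\quad\text{as }N\to\infty.
$$
\end{prop}

\begin{proof}
Both sides are Lipschitz in $\vp$, uniformly in $N$ and $h$. It is therefore enough to consider one continuous function $\vp$ on $\overline D$ from a countable dense family. The left-hand side equals $N^{1-d}(\log Z^{+,\vp^N}_{\La_N}-\log Z^+_{\La_N})$. By (I4) and the Borel--Cantelli Lemma it differs from its mean by $o(1)$ almost surely. The mean is
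$$
-T_N(\vp)+N^{1-d}\int_0^1\sum_{x\in\La_N}|\vp^N_x|\,\E\mu^{+,s|\vp^N|}_{\La_N}(\sigma_x)\,ds .
$$
Since $|\vp^N|=O(1/N)$, the last term tends to $m^*\|\vp\|_1$ by Lemma~\ref{l:mag}(a),(b).
\end{proof}

The next lemma is the converse of subadditivity. It shows that a cube in which a weak field imposes an interface contributes its full surface tension.

\begin{lem}\label{l:cube}
Fix $\nu\in\Sph$, $\kappa\in(0,\frac1{10})$, and $\lambda\ge1$. Suppose that $\La$ contains $Q:=Q^\nu_t(y)$, and that $\eta=u_{y,\nu}$ and $\vp=\frac\lambda t\,u_{y,\nu}$ on $Q$. Then there is a set $\La'$, with $\La\setminus Q\subset\La'\subset\La$, such that
$$
T(\eta,\vp,\La)\ge T(\eta,\vp,\La')+t^{d-1}\Big(\tau(\nu)-C\kappa-\frac C{\kappa\lambda}-o(1)\Big),
$$
where $o(1)\to0$ as $t\to+\infty$, uniformly in $y,\La,\eta$, and $\vp$.
\end{lem}

\begin{proof}
Set $\gamma:=\lambda/t$, $k:=\lfloor\kappa t\rfloor$, and $Q^\pm:=\{x\in Q:\pm(x-y)\cdot\nu>0\}$. Let $V^\pm_j$ be the set of sites at Euclidean distance greater than $j$ from $\R^d\setminus Q^\pm$. We freeze $V_k^+$, then $V_k^-$, and then a lateral boundary. By \eqref{freeze}, each operation increases $T$ by at most the corresponding value of $\rho$.

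\smallskip\noindent\textbf{Step 1.} We estimate the cost of freezing $S:=V^+_k$. Write $U:=V^+_0$ and
$$
\mu_1:=\mu^{+,|\vp|}_\La,\qquad\mu_0:=\mu^{\eta,\vp}_\La,\qquad\tilde\mu:=\mu_1(\,\cdot\,|\,\sigma=+1\text{ on }S).
$$
For $1\le j\le k$ and a configuration $\xi$ on $\partial V_j^+$, let $f(\xi):=\log\mu^{\xi,\gamma}_{V^+_j}(\sigma=+1\text{ on }S)$. Both $\mu_0$ and $\mu_1$ have the auxiliary field $\gamma$ on $U$, so $\mu_i(\sigma=+1\text{ on }S)=\mu_i(e^f)$.

Jensen's inequality gives $\log\mu_0(e^f)\ge\mu_0(f)$. On $\partial V_j^+$ the measure $\tilde\mu$ has density $e^f/\mu_1(e^f)$ with respect to $\mu_1$. Since relative entropy is nonnegative, $\log\mu_1(e^f)\le\tilde\mu(f)$. By (I2), flipping one spin changes $f$ by at most $8d\beta$. As $\tilde\mu$ dominates $\mu_0$, a monotone coupling yields
$$
\log\frac{\mu_1(\sigma=+1\text{ on }S)}{\mu_0(\sigma=+1\text{ on }S)}\le\tilde\mu(f)-\mu_0(f)\le4d\beta\sum_{x\in\partial V^+_j}\big(\tilde\mu(\sigma_x)-\mu_0(\sigma_x)\big).
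$$
The sets $\partial V_j^+$ are disjoint subsets of $U\setminus S$. Averaging over $j$ and using (I1), we get
$$
\rho(S)\le\frac{4d\beta}k\sum_{x\in U\setminus S}\Big(\E\mu^{+,\gamma}_{U\setminus S}(\sigma_x)-\E\mu^{-,\gamma}_U(\sigma_x)\Big).
$$
Since $\gamma\to0$, Lemma~\ref{l:mag}(a) gives
$$
\sum_{U\setminus S}\E\mu^{+,\gamma}_{U\setminus S}(\sigma_x)\le m^*\#(U\setminus S)+o(t^d),\qquad\sum_S\E\mu^{-,\gamma}_U(\sigma_x)\le m^*\#S+o(t^d).
$$
By Lemma~\ref{l:mag}(c), $\sum_U\E\mu^{-,\gamma}_U(\sigma_x)\ge m^*\#U-Ct^d/\lambda$. Combining these bounds,
$$
\rho(S)\le t^{d-1}\Big(\frac C{\kappa\lambda}+o(1)\Big).
$$
By (I3), the same bound holds when $V_k^-$ is frozen afterwards.

\smallskip\noindent\textbf{Step 2.} Let $t':=t-2k-4$, and let $B$ be the set of sites $x\in Q^\nu_{t'}(y)$ with $|(x-y)\cdot\nu|\le k$. For large $t$, the set $B$ does not meet $V^\pm_k$, and all but $C\kappa t^{d-1}$ sites of $\partial B$ lie in $V_k^+\cup V_k^-$. We freeze the remaining sites of $\partial B$, which lie in $Q$. By Lemma~\ref{l:T}(d) this costs at most $C\kappa t^{d-1}$.

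What is left of $\La$ is the union of $B$ and of a set $\La'\supset\La\setminus Q$, and no edge joins these two sets. So $T$ splits into two terms. Finally,
$$
T(\eta,\vp,B)\ge T(\eta,0,B)\ge T(\eta,0,Q^\nu_{t'}(y))\ge t^{d-1}(\tau(\nu)-C\kappa-o(1)).
$$
Here we used, in this order, Lemma~\ref{l:T}(c), inequality \eqref{subadd} with $J=0$, and Proposition~\ref{p:mean}.
\end{proof}

For $\vp\in L^1(D)$ and $E\subset D$ let $\Delta(\vp,E):=\int_D(|\vp|-\vp u_E)\ge0$.

\begin{prop}\label{p:var}
Let $E\subset D$ have finite perimeter.
\begin{itemize}
\item[(a)] For every $\vp\in L^1(D)$ we have $\limsup_NT_N(\vp)\le\Pt(E)+\Delta(\vp,E)$.
\item[(b)] For every $\delta>0$ there is $\vp\in L^1(D)$ with $\liminf_NT_N(\vp)\ge\Pt(E)+\Delta(\vp,E)-\delta$.
\end{itemize}
\end{prop}

\begin{proof}
(a) We may assume that $\vp$ is continuous on $\overline D$. We may also assume that $E$ is an open polyhedron with closure in $D$. Indeed, we can first contract $E$ towards the centre of $D$, and then approximate it by polyhedra in volume and perimeter \cite[Chapter 13]{Ma}. The energy $\Pt$ converges by Reshetnyak's theorem \cite[Theorem 2.39]{AFP}.

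Let $\eta_x:=u_E(x/N)$, which equals $1$ outside $\La_N$, and fix $s\ge1$. Tile each face of $NE$ by $(d-1)$-dimensional cubes of side $s+2$, oriented by $R_\nu$, where $\nu$ is the outer normal of the face. Discard the tiles within distance $Cs$ of the other faces. The discarded area is $o(N^{d-1})$. We apply \eqref{subadd} with the cubes $Q_i=Q^\nu_s(p_i)$ centred on the remaining tiles. Here
$$
\sum_i\sum_{Q_i}|\vp^N_x|=O(N^{d-2}),\qquad J\le\frac Cs\Per(E)N^{d-1}+o(N^{d-1}).
$$
Letting $N\to\infty$ and then $s\to\infty$, we obtain (a) from Proposition~\ref{p:mean}.

\smallskip
(b) Choose $\kappa$, and then $\lambda$, so that $C\kappa+C/(\kappa\lambda)\le\delta$ in Lemma~\ref{l:cube}. By De Giorgi's structure theorem and Morse's covering theorem \cite[Theorems 3.59 and 5.51]{AFP}, there are finitely many disjoint cubes $Q_i=Q^{\nu_i}_{r_i}(y_i)$, with $y_i\in\partial^*E$ and $\nu_i=\nu_E(y_i)$, such that
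$$
\int_{Q_i}|u_E-u_{y_i,\nu_i}|\le\frac\delta\lambda\,r_i^d,\qquad\sum_i\tau(\nu_i)r_i^{d-1}\ge\Pt(E)-\delta,\qquad\sum_ir_i^{d-1}\le A:=\Per(E)+1 .
$$
The cubes need not be contained in $D$. Define $\vp:=\sum_i\frac\lambda{r_i}u_{y_i,\nu_i}\chi_{Q_i}$ on $\R^d$. Since $u_E=1$ outside $D$,
\begin{equation}\label{err}
\Delta(\vp,E)+\int_{\R^d\setminus D}(|\vp|-\vp)=\int_{\R^d}(|\vp|-\vp u_E)\le\delta A .
\end{equation}

Let $\psi_x:=N^{-1}\vp(x/N)$, and let $\La$ be a finite set containing $\La_N$ and all the cubes $NQ_i$. By Lemma~\ref{l:T}(b), we can change the boundary condition $+$ into $u_{Ny_i,\nu_i}$ inside each $NQ_i$ without changing $T(+,\psi,\La)$. We apply Lemma~\ref{l:cube} to these cubes one after another, and then use $T\ge0$. This gives
$$
\liminf_{N\to\infty}N^{1-d}\,T(+,\psi,\La)\ge\sum_ir_i^{d-1}(\tau(\nu_i)-\delta)\ge\Pt(E)-\delta-\delta A .
$$
On the other hand, freezing $\La\setminus\La_N$ to $+1$ in \eqref{freeze} gives
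$$
T(+,\psi,\La)\le T(+,\psi,\La_N)+\sum_{\La\setminus\La_N}(|\psi_x|-\psi_x).
$$
By \eqref{err} we conclude that $\liminf_NT_N(\vp)\ge\Pt(E)+\Delta(\vp,E)-\delta(1+2A)$. Since $\delta$ is arbitrary, this proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pure}]
We fix a field $h$ for which Proposition~\ref{p:laplace} holds.

\smallskip\noindent\textbf{Step 1.} We prove the upper bound. Let $\vp$ be given by Proposition~\ref{p:var}(b), and let $U:=\{v:\int_D\vp v>m^*\int_D\vp u_E-\delta\}$. By Chebyshev's inequality and Proposition~\ref{p:laplace},
$$
\limsup_NN^{1-d}\log\mu_N(U)\le m^*\Delta(\vp,E)+\delta-\liminf_NT_N(\vp)\le-\Pt(E)+2\delta .
$$

\smallskip\noindent\textbf{Step 2.} Let $\mathcal Y:=\{v\in\X:|v|\le m^*\}$. We show that
\begin{equation}\label{super}
N^{1-d}\log\mu_N(F)\to-\infty\quad\text{for every closed set }F\subset\X\setminus\mathcal Y .
\end{equation}
Each $v\in F$ lies in an open set of the form $\{w:\int_D\vp w>m^*\|\vp\|_1+1\}$. Apply Chebyshev's inequality with $\lambda\vp$, and recall that $T_N\ge0$. This shows that the set has probability at most $\exp(-N^{d-1}(\lambda-o(1)))$, for every $\lambda>0$. Finitely many such sets cover $F$, so \eqref{super} holds.

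\smallskip\noindent\textbf{Step 3.} We prove the lower bound. Let $U$ be an open neighbourhood of $m^*u_E$, and let $g(v):=\int_D(m^*-vu_E)$. The function $g$ is continuous, $g\ge-1$, and $g(v)=\|v-m^*u_E\|_1$ on $\mathcal Y$. By compactness there is $\e>0$ such that $g>\e$ on $\mathcal Y\setminus U$. For $\delta>0$, the closed set $F:=(\{g\le\e\}\setminus U)\cup\{g\le-\delta\}$ does not meet $\mathcal Y$. For $\lambda>0$ we have
$$
\mu_N\big(e^{-\lambda N^{d-1}g(\sigma^N)}\big)\le e^{\lambda\delta N^{d-1}}\mu_N(U)+e^{-\lambda\e N^{d-1}}+e^{\lambda N^{d-1}}\mu_N(F).
$$
By Propositions \ref{p:laplace} and \ref{p:var}(a), applied with $\vp=\lambda u_E$, the left-hand side is at least $\exp(-N^{d-1}(\Pt(E)+o(1)))$. If $\lambda\e>\Pt(E)$, the last two terms are negligible, by \eqref{super}. Hence
$$
\liminf_NN^{1-d}\log\mu_N(U)\ge-\Pt(E)-\lambda\delta,
$$
and we let $\delta\to0$.
\end{proof}

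\begin{proof}[End of the proof of Theorem~\ref{t:cell}]
By Proposition~\ref{p:var}, $\Pt(E)=\sup_\vp\big(\limsup_NT_N(\vp)-\Delta(\vp,E)\big)$. Thus $\Pt$ is lower semicontinuous under $L^1$ convergence. A flat face with normal parallel to $p_1+p_2$ is a limit of corrugated faces with normals parallel to $p_1$ and $p_2$. Lower semicontinuity along this approximation gives $\tau(p_1+p_2)\le\tau(p_1)+\tau(p_2)$ for the homogeneous extension (see also \cite[Theorem 5.11]{AFP}).
\end{proof}

\section{Proof of the large deviation estimates: general profiles}\label{S:tight}

In this section $\beta>\beta_c$, and we prove Theorem~\ref{t:tight}. Let $K$ be a large integer, to be chosen, and set
$$
n:=\lceil N/K\rceil,\qquad\BB:=\{0,\dots,n-1\}^d,\qquad\La:=\{0,\dots,Kn-1\}^d,\qquad L:=\lceil n^{1/(2d)}\rceil .
$$

We use the Edwards--Sokal coupling \cite{Gr}. Let $\Phi_\La$ be the random-cluster measure on $\La$ with free boundary condition. Let $\bP_0$ be the law of $(\om,\sigma)$, where $\om$ has law $\Phi_\La$ and $\sigma$ gives independent fair signs to the clusters of $\om$. For a field $b$ define
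$$
\mathcal Z(b):=\bP_0\big(e^{\sum_\La b_x\sigma_x}\big),\qquad d\bP_b:=\mathcal Z(b)^{-1}e^{\sum_\La b_x\sigma_x}\,d\bP_0 .
$$
From now on $b:=\theta h$. Then $\sigma$ is distributed under $\bP_b$ as the RFIM with free boundary condition. Conditioning on the spins in $\La\setminus\La_N$ and comparing the boundary terms, we see that
\begin{equation}\label{compare}
\mu_N(U)\le e^{CN^{d-1}}\bP_b(\sigma^N\in U)\quad\text{for every }U\subset\X .
\end{equation}

Given two configurations $(\om,\sigma)$ and $(\om',\sigma')$, a \emph{link} is an edge that is open in $\om$ or in $\om'$ and has both endpoints in $\{\sigma\ne\sigma'\}$. The \emph{link clusters} are the components into which the links divide $\{\sigma\ne\sigma'\}$. The difference $\sigma-\sigma'$ is constant on each of them. The following lemma is a version of \cite[Section 3]{AHP}.

\begin{lem}\label{l:swap}
Let the two configurations be independent with law $\bP_b$. Given the link clusters, the values of $\sigma-\sigma'$ on them are independent and uniform in $\{\pm2\}$. The same holds for the coupling in a finite box with plus boundary condition.
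\end{lem}

\begin{proof}
Given a link cluster, exchange $\sigma$ and $\sigma'$ on it, and exchange $\om$ and $\om'$ on the edges touching it. An edge leaving the cluster either ends where $\sigma=\sigma'$ or is closed in both configurations. So spins remain constant along open edges. The exchange is an involution that preserves the product weight and the link clusters. It reverses $\sigma-\sigma'$ on the given cluster only.
\end{proof}

Let $(\om^i,\sigma^i)$, $i=0,1,2$, be three configurations on $\La$, and let $\bP:=\bP_b^{\otimes3}$. We call the points $z\in\BB$ \emph{blocks}, and we set
$$
B^j_z:=Kz+[-jK,(j+1)K)^d,\qquad B_z:=B^0_z,\qquad\widehat A:=\La\cap\bigcup_{z\in A}B_z\quad\text{for }A\subset\Z^d .
$$
A block $z$ is \emph{interior} if $B^6_z\subset\La$.

\begin{defn}[Good blocks]\label{d:good}
An interior block $z$ is \emph{good} if the following hold.
\begin{itemize}
\item[(a)] For each $i$, the restriction of $\om^i$ to $B^2_z$ has exactly one cluster $G^i_z$ of diameter at least $K$, and $G^i_z$ meets $B_z$. We denote by $s^i_z$ the value of $\sigma^i$ on $G_z^i$.
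\item[(b)] For each $i\ne j$, no site of $B_z$ is joined to a site at distance $K$ by links of the pair $(\om^i,s^i_z\sigma^i)$, $(\om^j,s^j_z\sigma^j)$.
\end{itemize}
All other blocks of $\BB$ are \emph{bad}.
\end{defn}

Condition (b) involves only the sites of $B^1_z$. If (a) holds, each such site lies either in $G^i_z$ or in a cluster of $\om^i$ of diameter less than $K$, contained in $B_z^2$. Under $\bP_0^{\otimes3}$, given the $\om^i$ and the signs of all other clusters, the values of $s^i_z\sigma^i$ on these small clusters are independent fair signs. Hence the conditional probability that $z$ is bad is a function $\pi_z$ of the three edge configurations in $B^2_z$, with $\pi_z=1$ if (a) fails. Moreover, for interior blocks at mutual distance greater than $12$, the probability that all are bad, given the $\om^i$, is $\prod_z\pi_z$.

\begin{lem}\label{l:block}
There are numbers $\delta_K$, tending to $0$ as $K\to\infty$, with the following property. For every interior block $z$, the $\Phi_\La^{\otimes3}$-expectation of $\pi_z$, given the edges not in $B^6_z$, is at most $\delta_K$.
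\end{lem}

\begin{proof}
The measure $\Phi_\La$ is obtained from $\Phi$ by conditioning the edges leaving $\La$ to be closed. By Theorem~\ref{t:known}(d) with $r=3K$, we can therefore take $\delta_K:=8\int\pi_z\,d\Phi^{\otimes3}$.

This integral is the probability that $z$ is bad for three independent copies of the infinite volume plus coupling, in which the infinite cluster has sign $+1$. By Theorem~\ref{t:known}(b), with probability tending to $1$, condition (a) holds and $s^i_z=1$ for all $i$.

In a finite box with plus boundary condition and no field, Lemma~\ref{l:swap} shows that $x$ and $y$ lie in the same link cluster with probability
$$
\tfrac14\big\langle(\sigma_x-\sigma'_x)(\sigma_y-\sigma'_y)\big\rangle=\tfrac12\big(\langle\sigma_x\sigma_y\rangle-\langle\sigma_x\rangle\langle\sigma_y\rangle\big).
$$
This bounds the probability of the local event that $x$ and $y$ are joined by links within $B^1_z$. We pass to the infinite volume limit and use Theorem~\ref{t:known}(c). The probability that some site of $B_z$ is joined by links to a site at distance $K$ is then at most $CK^{2d}e^{-cK}$, which tends to $0$.
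\end{proof}

We now define the contours. A block is \emph{spoiled} if it is within distance $8$ of a bad block. A $*$-component of the set of spoiled blocks is \emph{large} if its diameter is at least $L$, and \emph{small} otherwise. Let $\boldsymbol\Gamma$ be the union of the large components. For large $n$ it contains the outer layer of $\BB$.

For a small component $\Sigma$, let $\fil(\Sigma)$ be the complement of the infinite $*$-component of $\Z^d\setminus\Sigma$. Let $\partial_*\Sigma$ be the set of points outside $\fil(\Sigma)$ that are $*$-adjacent to $\Sigma$. The set $\partial_*\Sigma$ consists of unspoiled blocks, and it is $*$-connected (see \cite{Ti} or \cite[Appendix B.15]{FV}). A block outside $\boldsymbol\Gamma$ is \emph{exposed} if it lies in none of the sets $\fil(\Sigma)$. Exposed blocks are unspoiled, hence good.

\begin{lem}\label{l:labels}
Let $V$ be a $*$-component of $\BB\setminus\boldsymbol\Gamma$.
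\begin{itemize}
\item[(a)] The blocks of $V$ that are $*$-adjacent to $\boldsymbol\Gamma$ are exposed. For each $i$, the clusters $G^i_y$, with $y\in V$ exposed, are connected to each other by edges of $\om^i$ lying in sets $B^2_{y'}$ with $y'$ unspoiled. In particular, $s^i_y$ has the same value $s^i_V$ for all these $y$.
\item[(b)] If $s^i_V=s^j_V$, every link cluster of the pair $(i,j)$ that meets $\widehat V$ has diameter at most $2KL$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Since $\fil(\Sigma)$ has diameter less than $L$, it meets no large component. The first claim follows.

Join two exposed blocks of $V$ by a $*$-path in $V$. If the path meets a small component $\Sigma$, replace the part between its first entrance into $\fil(\Sigma)$ and its last exit by a path in $\partial_*\Sigma$. After finitely many replacements the path is unspoiled. If $y$ and $y'$ are $*$-adjacent good blocks, then $G^i_y$ contains a connected subset of $B^1_y\subset B^2_{y'}$ of diameter at least $K$. This subset lies in $G^i_{y'}$, which proves (a).

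(b) By Definition~\ref{d:good}(b), a link cluster that meets $B_y$, with $y\in V$ exposed, has diameter less than $2K$. Suppose now that $y\in V$ is not exposed, and choose $\Sigma$ so that $\fil(\Sigma)$ is maximal among the fills containing $y$. The blocks of $\partial_*\Sigma$ lie in $V$. They are exposed: if one of them were in $\fil(\Sigma')$, this set would strictly contain $\fil(\Sigma)$. A link cluster meeting $B_y$ therefore either meets an exposed block of $V$ or stays within the blocks of $\fil(\Sigma)$.
\end{proof}

Let $\G_k$ be the family of sets $\Gamma\subset\BB$ with $\#\Gamma=k$, all of whose $*$-components have diameter at least $L$. Let $\Gamma^+$ be the set of blocks within distance $2$ of $\Gamma$. For $A\subset\Z^d$, let $b^A$ be the field obtained by reversing the sign of $b$ on $\widehat A$.

In Proposition~\ref{p:disorder} of the Appendix we prove that $\#\G_k\le e^{Ck}$, and that the following holds if $\theta$ is small, depending on $K$. Almost surely, for all large $n$, all $k\ge n^{d-1}$, and all $\Gamma\in\G_k$,
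\begin{equation}\label{disorder}
\sum_{x\in\widehat{\Gamma^+}}|b_x|\le k,\qquad\mathcal Z(b^A)\le e^k\mathcal Z(b)\quad\text{for every }A\subset\BB\text{ with }\partial A\subset\Gamma .
\end{equation}

\begin{prop}[Peierls estimate]\label{p:peierls}
There are $K$, $\theta_1>0$, and $C_0\ge1$, depending only on $d$ and $\beta$, such that for $\theta\le\theta_1$, almost surely, for all large $n$,
$$
\bP(\#\boldsymbol\Gamma=k)\le e^{-k}\quad\text{for every }k\ge C_0n^{d-1}.
$$
\end{prop}

\begin{proof}
Every block of $\boldsymbol\Gamma$ is within distance $8$ of a bad block of $\boldsymbol\Gamma$, and only $Cn^{d-1}$ blocks are not interior. So if $\#\boldsymbol\Gamma=k\ge C_0n^{d-1}$, with $C_0$ large, then $\boldsymbol\Gamma$ contains at least $ck$ interior bad blocks at mutual distance greater than $12$.

Fix $\Gamma\in\G_k$ and a set $\Gamma'\subset\Gamma$ of at least $ck$ interior blocks with this separation. There are at most $e^{Ck}$ such pairs. Let $\mathcal E$ be the event that $\boldsymbol\Gamma=\Gamma$ and that all blocks of $\Gamma'$ are bad. We may assume that $\mathcal E$ is not empty, so that $B^6_z\subset\widehat\Gamma$ for every $z\in\Gamma'$. We also assume \eqref{disorder}.

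\smallskip\noindent\textbf{Step 1.} We describe the clusters away from $\Gamma$. For an edge configuration $\om$, let $\bar\om$ be obtained by closing the edges inside each $B^6_z$, $z\in\Gamma'$. Let $\mathcal C$ be the family of clusters of $\bar\om$ that do not meet $\widehat\Gamma$. These are also clusters of $\om$, and each lies in $\widehat V$ for a single $*$-component $V$ of $\BB\setminus\Gamma$.

Let $Y_V$ be the set of sites of $\widehat V\setminus\widehat{\Gamma^+}$ whose $\bar\om$-cluster meets $\widehat\Gamma$. The sets in $\mathcal C$ and the sets $Y_V$ are disjoint, and they cover $\La\setminus\widehat{\Gamma^+}$. We call $\bar\om$ \emph{admissible} if each $Y_V$ is contained in a single cluster of $\bar\om$.

On $\mathcal E$ all three configurations $\bar\om^i$ are admissible. Indeed, take an open path from $x\in Y_V$ to $\widehat\Gamma$. Just before it first enters $\widehat\Gamma$, it visits a site $x'\in B_y$, where $y\in V$ is adjacent to $\Gamma$. The distance from $x'$ to $x$ is greater than $K$, so $x'\in G^i_y$. By Lemma~\ref{l:labels}(a), all these clusters $G_y^i$ are connected. The connections survive in $\bar\om^i$, because $B^2_{y'}\cap B^6_z=\emptyset$ when $y'$ is unspoiled and $z$ is bad.

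\smallskip\noindent\textbf{Step 2.} We bound the weight of $\mathcal E$ from above. Write $b(Y):=\sum_{x\in Y}b_x$. For admissible $\bar\om$ set
$$
w(\bar\om):=\prod_{Y\in\mathcal C}\cosh b(Y)\;\prod_Ve^{|b(Y_V)|},
$$
and set $w(\bar\om):=0$ otherwise. On $\mathcal E$, the first inequality in \eqref{disorder} gives, for each replica,
$$
\sum_xb_x\sigma_x\le\sum_{Y\in\mathcal C}\sigma_Yb(Y)+\sum_V|b(Y_V)|+k,
$$
where $\sigma_Y$ is the sign of $Y$. Whether the blocks of $\Gamma'$ are bad does not depend on the signs $\sigma_Y$, $Y\in\mathcal C$. We average over the signs, and then apply Lemma~\ref{l:block} to the disjoint sets $B^6_z$ one after another. This gives
\begin{equation}\label{upper}
\mathcal Z(b)^3\,\bP(\mathcal E)\le e^{3k}\int\prod_{i=0}^2w(\bar\om^i)\prod_{z\in\Gamma'}\pi_z\,d\Phi_\La^{\otimes3}\le e^{3k}\,\delta_K^{\#\Gamma'}\Big(\int w(\bar\om)\,d\Phi_\La\Big)^3 .
\end{equation}

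\smallskip\noindent\textbf{Step 3.} We compare $w$ with a partition function by flipping the field. Let $p\le2dk$ be the number of components $V$. For admissible $\bar\om$, let $A$ be the union of the components with $b(Y_V)<0$. Then $b^A(Y_V)=|b(Y_V)|$ for every $V$, and $\cosh b^A(Y)=\cosh b(Y)$ for every $Y\in\mathcal C$.

Given $\om$, all the sets $Y_V$ receive the sign $+1$ with $\bP_0$-probability at least $2^{-p}$, independently of the signs of the clusters in $\mathcal C$. Hence
$$
\bP_0\big(e^{\sum_xb^A_x\sigma_x}\,\big|\,\om\big)\ge2^{-p}e^{-k}\,w(\bar\om).
$$
There are $2^p$ possible sets $A$, and all satisfy $\partial A\subset\Gamma$. By the second inequality in \eqref{disorder},
$$
\int w(\bar\om)\,d\Phi_\La\le2^pe^k\sum_A\mathcal Z(b^A)\le4^pe^{2k}\mathcal Z(b).
$$

We insert this bound in \eqref{upper} and sum over the pairs $(\Gamma,\Gamma')$. When $\delta_K\le1$ this gives $\bP(\#\boldsymbol\Gamma=k)\le e^{Ck}\delta_K^{ck}$, where $C$ and $c$ do not depend on $K$. We choose $K$ so that $e^C\delta_K^c\le e^{-1}$, and then $\theta_1$ so that \eqref{disorder} holds.
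\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:tight}]
Fix $K$ as in Proposition~\ref{p:peierls}. By Theorem~\ref{t:known}(a) we can choose $\theta_0\le\theta_1$ so that $m^*>0$ for $\theta\le\theta_0$. We fix a field $h$ for which Theorem~\ref{t:pure} and Proposition~\ref{p:peierls} hold.

\smallskip\noindent\textbf{Step 1.} We introduce a typical event. For $i\ne j$, let $f^{ij}$ equal $\sigma^i-\sigma^j$ on the link clusters of diameter at most $2KL$, and $0$ elsewhere. Given $a\ge C_0$, let $\mathcal A_N$ be the event that
$$
\#\boldsymbol\Gamma\le aN^{d-1}\quad\text{and}\quad\Big|\sum_{x\in q}f^{ij}_x\Big|\le N^{d-1/8}\quad\text{for all }i\ne j\text{ and all rectangular boxes }q\subset\La_N .
$$
The link clusters in question have at most $C_KN^{1/2}$ sites. By Lemma~\ref{l:swap} and Hoeffding's inequality, each sum violates its bound with probability at most $2\exp(-c_KN^{d-3/4})$. There are at most $N^{2d}$ boxes. Together with Proposition~\ref{p:peierls}, this gives
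\begin{equation}\label{typical}
\bP(\mathcal A_N^c)\le3e^{-aN^{d-1}}\quad\text{for large }N .
\end{equation}

\smallskip\noindent\textbf{Step 2.} Consider triples in $\mathcal A_N$, along a subsequence, whose profiles converge in $\X$ to $v^0,v^1,v^2$. We claim that there are functions $s^i\colon D\to\{\pm1\}$ such that
\begin{equation}\label{agree}
\Per(\{s^i=-1\})\le C_Ka,\qquad v^i=v^j\ \text{ a.e. on }\{s^i=s^j\}.
\end{equation}
Let $s^i_N$ be the profile of the configuration equal to $s^i_V$ on each $\widehat V$ and to $1$ on $\widehat{\boldsymbol\Gamma}$. It jumps only across faces of blocks of $\boldsymbol\Gamma$, so $\Per(\{s^i_N=-1\})\le C_Ka$. Along a further subsequence, $s^i_N\to s^i$ in $L^1(D)$, and the perimeter bound passes to the limit.

By Lemma~\ref{l:labels}(b), $\sigma^i-\sigma^j=f^{ij}$ on $\widehat V$ whenever $s^i_V=s^j_V$. The profile of $f^{ij}$ tends to $0$ weakly$^*$, and $N^{-d}\#\widehat{\boldsymbol\Gamma}\to0$. Therefore $|v^i-v^j|\le|s^i-s^j|$ a.e., which proves \eqref{agree}.

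\smallskip\noindent\textbf{Step 3.} Let $a':=2C_Ka$, and let $F\subset\X\setminus\X_{a'}$ be closed. We claim that the constants $\pm m^*$ have open neighbourhoods $U_\pm$ such that, for large $N$, no triple in $\mathcal A_N$ has its profiles in $F\times U_+\times U_-$.

Otherwise we shrink the neighbourhoods and apply Step 2, obtaining $v^0\in F$, $v^1=m^*$, and $v^2=-m^*$. Since $m^*>0$, \eqref{agree} forces $s^1\ne s^2$ a.e. Thus $s^0$ agrees a.e.\ with exactly one of $s^1$ and $s^2$. It follows that $v^0=m^*u_E$ with $E:=\{s^0\ne s^1\}$. Then $v^0\in\X_{a'}$, a contradiction.

By the claim, \eqref{compare}, and \eqref{typical},
$$
\mu_N(F)\,\mu_N(U_+)\,\mu_N(U_-)\le3e^{(C-a)N^{d-1}}\quad\text{for large }N.
$$
Theorem~\ref{t:pure}, applied with $E=\emptyset$ and $E=D$, gives $\mu_N(U_+)\mu_N(U_-)\ge\exp(-N^{d-1}(\Pt(D)+o(1)))$. Hence
$$
\limsup_{N\to\infty}N^{1-d}\log\mu_N(F)\le C+\Pt(D)-a,
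$$
and the right-hand side is at most $-M$ when $a$ is large.
\end{proof}

\section*{Appendix. Estimates on the disorder}
\setcounter{thm}{0}
\setcounter{equation}{0}
\renewcommand{\thethm}{A.\arabic{thm}}
\renewcommand{\theequation}{A.\arabic{equation}}

Here we prove the estimate used in Proposition~\ref{p:peierls}. It extends the bound of \cite{Ch,FFS,DZ} for a single contour to families of large contours. The notation is that of Section~\ref{S:tight}, and $n$ is assumed large.

\begin{prop}\label{p:disorder}
We have $\#\G_k\le e^{Ck}$. Moreover, for every $K$ there is $\theta_1>0$ such that, for $\theta\le\theta_1$, almost surely \eqref{disorder} holds for all large $n$, all $k\ge n^{d-1}$, and all $\Gamma\in\G_k$.
\end{prop}

We need a counting lemma.

\begin{lem}\label{l:count}
For $1\le j\le k$, the number of sets with at most $j$ elements that are contained in some $\Gamma\in\G_k$ is at most
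$$
\exp\big(Cj\log(2k/j)+C\min\{j,k/L\}\log n\big).
$$
\end{lem}

\begin{proof}
The set $\Gamma$ has at most $k/L$ components. Each is covered by a $*$-walk whose length is at most twice its cardinality. List the elements $y_1,\dots,y_i$ of a subset component by component, in the order of first visit. Put $y_0:=0$ and $z_l:=y_l-y_{l-1}$.

At most $\min\{j,k/L\}$ of these steps enter a new component, and each of them has length at most $n$. The other steps have total length at most $2k$. By concavity,
$$
\sum_l\log(2+|z_l|_\infty)\le X:=j\log(2+2k/j)+\min\{j,k/L\}\log(2+n).
$$
The number of sequences of length $i$ that satisfy this inequality is at most
$$
e^{(d+1)X}\Big(\sum_{z\in\Z^d}(2+|z|_\infty)^{-d-1}\Big)^i .
$$
Summing over $i\le j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:disorder}]
Lemma~\ref{l:count} with $j=k$ gives $\#\G_k\le e^{Ck}$, since $\log n\le L$. The set $\widehat{\Gamma^+}$ has at most $(5K)^dk$ sites. For every $t>0$, the first inequality in \eqref{disorder} therefore fails for some $\Gamma\in\G_k$ with probability at most
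$$
e^{Ck}e^{-tk}\big(\E e^{t\theta|h_0|}\big)^{(5K)^dk}.
$$
This is at most $e^{-k}$ if $t=C+2$ and $\theta$ is small. It remains to prove the second inequality.

\smallskip\noindent\textbf{Step 1.} We approximate $A$ at dyadic scales. Let $A\subset\BB$ satisfy $\partial A\subset\Gamma\in\G_k$, so that at most $2dk$ edges leave $A$. For $r=1,2,4,\dots$, let $A_r$ be the union of the cubes $rz+[0,r)^d$, $z\in\Z^d$, more than half of whose points lie in $A$. In particular $A_1=A$.

We use the discrete Poincar\'e inequality in a box $q$ with sides between $r$ and $2r$. It states that $\min\{\#(q\cap A),\#(q\setminus A)\}$ is at most $Cr$ times the number of edges in $q$ that leave $A$. Applied to single cubes, it gives $\#(A\triangle A_r)\le Crk$, and hence
\begin{equation}\label{symdiff}
\#(A_r\triangle A_{2r})\le Crk .
\end{equation}
If a cube of $A_r$ shares a face with a cube not in $A_r$, the same inequality shows that their union contains at least $cr^{d-1}$ edges leaving $A$. So $A_r$ has at most $C_1kr^{1-d}$ boundary faces, and next to each of them one of the two cubes contains a point of $\Gamma$. In particular, $A_r=\emptyset$ when $r^{d-1}>C_1k$.

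\smallskip\noindent\textbf{Step 2.} We count the possible sets $A_r$ for $r^{d-1}\le C_1k$. Mark one point of $\Gamma$ for each boundary face. There are at most $j:=\min\{k,\lfloor C_1kr^{1-d}\rfloor\}$ marked points. Given these points, there are at most $2^{2dj}$ choices for the set of boundary faces, and this set determines $A_r$.

If $r^{d-1}\log n\le L$, then $(k/L)\log n\le kr^{1-d}$. Otherwise $\log n\le C\log(2r)$. In both cases, Lemma~\ref{l:count} shows that the number of possible pairs $(A_r,A_{2r})$, as $\Gamma$ and $A$ vary, is at most
\begin{equation}\label{entropy}
\exp\big(Ckr^{1-d}\log(2r)\big)\le\exp\big(Ckr^{-3/2}\big),
\end{equation}
where we used $d\ge3$.

\smallskip\noindent\textbf{Step 3.} Set $H(A):=\log\mathcal Z(b^A)$. Condition on $h$ outside the blocks of $A\triangle A'$. Then $H(A)-H(A')$ is an odd function of the remaining variables, with Lipschitz constant at most $2\theta(K^d\#(A\triangle A'))^{1/2}$. By (I4) and \eqref{symdiff}, for each pair counted in \eqref{entropy},
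$$
\PP\Big(H(A_r)-H(A_{2r})>\tfrac1{10}kr^{-1/4}\Big)\le\exp\Big(-\frac{c\,kr^{-3/2}}{\theta^2K^d}\Big).
$$
If $\theta^2K^d$ is small, the probability that this happens for some pair at scale $r$ is at most $\exp(-kr^{-3/2})$. The relevant scales satisfy $r\le Ck^{1/2}$. So, outside an event of probability at most $C\exp(-ck^{1/4})$, for all $\Gamma\in\G_k$ and all $A$ as above,
$$
H(A)-H(\emptyset)=\sum_r\big(H(A_r)-H(A_{2r})\big)\le\frac k{10}\sum_{l\ge0}2^{-l/4}\le k .
$$
The exceptional probabilities are summable over $k\ge n^{d-1}$ and over $n$. The Borel--Cantelli Lemma concludes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AHP} M. Aizenman, M. Harel, R. Peled, Exponential decay of correlations in the 2D random field Ising model. \emph{J. Stat. Phys.} 180 (2020), 304--331.

\bibitem{AP} M. Aizenman, R. Peled, A power-law upper bound on the correlations in the 2D random field Ising model. \emph{Comm. Math. Phys.} 372 (2019), 865--892.

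\bibitem{AW} M. Aizenman, J. Wehr, Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130 (1990), 489--528.

\bibitem{ACR} R. Alicandro, M. Cicalese, M. Ruf, Domain formation in magnetic polymer composites: an approach via stochastic homogenization. \emph{Arch. Ration. Mech. Anal.} 218 (2015), 945--984.

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.

\bibitem{vdB} J. van den Berg, A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. \emph{Comm. Math. Phys.} 152 (1993), 161--166.

\bibitem{Bo99} T. Bodineau, The Wulff construction in three and more dimensions. \emph{Comm. Math. Phys.} 207 (1999), 197--229.

\bibitem{Bo05} T. Bodineau, Slab percolation for the Ising model. \emph{Probab. Theory Related Fields} 132 (2005), 83--118.

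\bibitem{Bo06} T. Bodineau, Translation invariant Gibbs states for the Ising model. \emph{Probab. Theory Related Fields} 135 (2006), 153--168.

\bibitem{BoK} A. Bovier, C. K\"ulske, A rigorous renormalization group method for interfaces in random media. \emph{Rev. Math. Phys.} 6 (1994), 413--496.

\bibitem{BP} A. Braides, A. Piatnitski, Homogenization of surface and length energies for spin systems. \emph{J. Funct. Anal.} 264 (2013), 1296--1328.

\bibitem{BK} J. Bricmont, A. Kupiainen, Phase transition in the 3d random field Ising model. \emph{Comm. Math. Phys.} 116 (1988), 539--572.

\bibitem{CDMSZ} F. Cagnetti, G. Dal Maso, L. Scardia, C. I. Zeppieri, Stochastic homogenisation of free-discontinuity problems. \emph{Arch. Ration. Mech. Anal.} 233 (2019), 935--974.

\bibitem{CP} R. Cerf, \'A. Pisztora, On the Wulff crystal in the Ising model. \emph{Ann. Probab.} 28 (2000), 947--1017.

\bibitem{Ch} J. T. Chalker, On the lower critical dimensionality of the Ising model in a random field. \emph{J. Phys. C} 16 (1983), 6615--6622.

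\bibitem{DLX} J. Ding, Y. Liu, A. Xia, Long range order for three-dimensional random field Ising model throughout the entire low temperature regime. \emph{Invent. Math.} 238 (2024); arXiv:2209.13998.

\bibitem{DZ} J. Ding, Z. Zhuang, Long range order for random field Ising and Potts models. \emph{Comm. Pure Appl. Math.} 77 (2024), 37--51.

\bibitem{DO} N. Dirr, E. Orlandi, Sharp-interface limit of a Ginzburg--Landau functional with a random external field. \emph{SIAM J. Math. Anal.} 41 (2009), 781--824.

\bibitem{DKS} R. Dobrushin, R. Koteck\'y, S. Shlosman, \emph{Wulff Construction: A Global Shape from Local Interaction}. American Mathematical Society, 1992.

\bibitem{DGR} H. Duminil-Copin, S. Goswami, A. Raoufi, Exponential decay of truncated correlations for the Ising model in any dimension for all but the critical temperature. \emph{Comm. Math. Phys.} 374 (2020), 891--921; arXiv:1808.00439.

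\bibitem{FFS} D. S. Fisher, J. Fr\"ohlich, T. Spencer, The Ising model in a random magnetic field. \emph{J. Stat. Phys.} 34 (1984), 863--870.

\bibitem{FM} I. Fonseca, S. M\"uller, A uniqueness proof for the Wulff theorem. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 119 (1991), 125--136.

\bibitem{FV} S. Friedli, Y. Velenik, \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2017.

\bibitem{Gr} G. Grimmett, \emph{The Random-Cluster Model}. Springer, 2006.

\bibitem{Im} J. Z. Imbrie, The ground state of the three-dimensional random-field Ising model. \emph{Comm. Math. Phys.} 98 (1985), 145--176.

\bibitem{IS} D. Ioffe, R. H. Schonmann, Dobrushin--Koteck\'y--Shlosman theorem up to the critical temperature. \emph{Comm. Math. Phys.} 199 (1998), 117--167.

\bibitem{Ma} F. Maggi, \emph{Sets of Finite Perimeter and Geometric Variational Problems}. Cambridge University Press, 2012.

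\bibitem{MMR} A. Messager, S. Miracle-Sol\'e, J. Ruiz, Convexity properties of the surface tension and equilibrium crystals. \emph{J. Stat. Phys.} 67 (1992), 449--470.

\bibitem{Pi} \'A. Pisztora, Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104 (1996), 427--466.

\bibitem{SS} R. H. Schonmann, S. Shlosman, Constrained variational problem with applications to the Ising model. \emph{J. Stat. Phys.} 83 (1996), 867--905.

\bibitem{Sh} S. Sheffield, \emph{Random Surfaces}. Ast\'erisque 304, 2005.

\bibitem{Ti} \'A. Tim\'ar, Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013), 475--480.

\bibitem{Wo} M. Wouts, Surface tension in the dilute Ising model. The Wulff construction. \emph{Comm. Math. Phys.} 289 (2009), 157--204.

\end{thebibliography}

\end{document}
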